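\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\mw}{mw}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\newcommand{\ZZ}{\mathbb{Z}}
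\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}

\title[First Hochschild cohomology and complexity]{On the first Hochschild cohomology and the complexity of a finite-dimensional algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a finite-dimensional self-injective algebra, of any representation type, over an algebraically closed field of characteristic zero. We show that the Lie algebra $\HH^1(A)$ is constrained by the growth of minimal projective resolutions: if it contains a simple Lie algebra $\g$, then the complexity of $A$ exceeds the smallest dimension of a flag variety of $\g$. In particular, $\HH^1(A)$ is solvable in complexity one, and its simple factors are copies of $\mathfrak{sl}_2$ in complexity two. If $A$ has finitely generated cohomology, we prove that $\HH^1(A)$ acts on the support variety with nilpotent kernel. If $A$ is connected and periodic, then $\HH^1(A)$ has a nilpotent ideal of codimension at most one. The proofs use reduction modulo $p$ and the Frobenius map of topological Hochschild homology.
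\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The first Hochschild cohomology $\HH^1(A)$ of a finite-dimensional algebra $A$ is the Lie algebra of derivations of $A$ modulo the inner ones. In characteristic zero it is the Lie algebra of the outer automorphism group, and so it records the continuous symmetries of the module category. One expects that an algebra with a manageable representation theory cannot have a large simple group of symmetries.

Chaparro, Schroll and Solotar \cite{CSS} made this expectation precise by asking whether $\HH^1(A)$ is solvable, with few exceptions, when $A$ is tame. Eisele and Raedschelders \cite{ER} settled their question. In characteristic zero they showed that the semisimple part of $\HH^1(A)$ is a sum of copies of $\mathfrak{sl}_2$ for tame $A$, determined the number of copies, and proved that there are none if $A$ is representation-finite. Their starting point is that the quiver of a non-wild algebra has at most two parallel arrows.

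Most algebras are wild, and this includes many with excellent homological properties, such as almost all preprojective algebras of Dynkin type. For self-injective algebras there is a finer measure of size, which still distinguishes between wild algebras. Write
\[
b_n(A)=\dim \Ext^n_A(A/\rad A,A/\rad A).
\]
The \emph{complexity} $\cx(A)$ is the least integer $c\geq 0$ with $b_n(A)=O(n^{c-1})$, or $\infty$ if there is none. This suggests the following version of the question.

\begin{ques}\label{q}
Does the complexity of a self-injective algebra $A$ restrict the simple factors of $\HH^1(A)$? In particular, is $\HH^1(A)$ solvable whenever $A$ is periodic?
\end{ques}

We answer both parts affirmatively over an algebraically closed field $k$ of characteristic zero. A restriction on the characteristic is needed, as $k[x]/(x^p)$ shows (see \S\ref{sec:examples}).

\subsection{A general growth theorem}
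A one-parameter group of automorphisms of $A$ gives a $\ZZ$-grading, which usually takes both positive and negative values. We refer to the degree in such a grading as the \emph{weight}. Everything in this paper follows from one inequality, Theorem~\ref{thm:weights}, which is valid for all finite-dimensional algebras. Its simplest case says the following: if the Hochschild homology of $A$ contains a single non-zero class of positive weight, then the largest weight in the $n$-th term of the minimal bimodule resolution of $A$ grows at least linearly with $n$. No finite generation hypothesis is involved.

\subsection{Algebras of finite complexity}
For a simple Lie algebra $\g$ with simply connected group $G$, let $d(\g)$ be the smallest dimension of $G/P$, where $P$ runs over the proper parabolic subgroups. Its values are as follows, where $n\geq 4$ in type $D_n$.
\[
\begin{array}{c|ccccccccc}
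\g & A_n & B_n & C_n & D_n & G_2 & F_4 & E_6 & E_7 & E_8\\ \hline
d(\g) & n & 2n-1 & 2n-1 & 2n-2 & 5 & 15 & 16 & 27 & 57
\end{array}
\]

\begin{thm}[see Theorem \ref{thm:main} and Corollary \ref{cor:small}]\label{thm:main-intro}
Let $A$ be self-injective or local, and let $\g$ be a simple Lie subalgebra of $\HH^1(A)$. Then there is an $\varepsilon>0$ such that
\[
b_n(A)\geq \varepsilon\, n^{d(\g)}\qquad\text{for all } n\geq 1 .
\]
Hence $\cx(A)\geq d(\g)+1$. In particular, $\HH^1(A)$ is solvable if $\cx(A)\leq 1$, and $\HH^1(A)\cong\mathfrak{sl}_2^{\oplus m}\ltimes\mathfrak r$ with $\mathfrak r$ solvable if $\cx(A)\leq 2$.
\end{thm}

The bound is attained for all classical types and for $G_2$. Passing to trivial extensions gives an analogue for algebras of finite global dimension, with the growth of the Serre functor in place of the complexity (Corollary~\ref{cor:serre}).

The same method also says something about the solvable part of $\HH^1(A)$. When the finite generation condition (Fg) of \cite{SS,EHSST} holds, $\cx(A)$ is the dimension of the support variety $V_A$, and the Gerstenhaber bracket lets $\HH^1(A)$ act on $V_A$ by vector fields.

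\begin{thm}[see Theorems \ref{thm:fg} and \ref{thm:periodic}, and Corollary \ref{cor:two}]\label{thm:second-intro}
Let $A$ be a connected self-injective algebra.
\begin{enumerate}
\item If $A$ satisfies \textup{(Fg)}, then the kernel of the action of $\HH^1(A)$ on $V_A$ is nilpotent.
\item If $A$ satisfies \textup{(Fg)} and $\cx(A)=2$, then the semisimple part of $\HH^1(A)$ is $0$ or $\mathfrak{sl}_2$.
\item If all simple $A$-modules are periodic, then $\HH^1(A)$ has a nilpotent ideal of codimension at most one.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{thm:main-intro}}
There are two ideas. The first is that $G$ acts on each $\Ext^n_A(A/\rad A,A/\rad A)$, and that a representation containing a weight of size about $n$ has dimension at least about $n^{d(\g)}$. It is therefore enough to make the weights grow. The geometric model is Matsumura's theorem \cite{Mats} that a variety with a non-trivial action of a connected linear group is ruled, so that its canonical bundle cannot be trivial. The only class of non-zero weight at our disposal is a root vector in $\HH^1(A)$, and taking cup powers is useless because its square is zero.

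The second idea is to replace cup powers by Frobenius. After reduction modulo a large prime $p$, a Hochschild homology class of weight $\lambda$ gives rise to a class of weight $p\lambda$. We need to know that the new class is non-zero, and that its homological degree is at most a constant times $p$. Both facts are obtained by mapping to the Hochschild homology of an algebra of finite global dimension which has $A$ as an idempotent subalgebra. Now suppose that one syzygy in characteristic zero had weights that were too small. Its tensor powers would then give, for almost all $p$, a resolution with no room for the class of weight $p\lambda$.

\subsection{Relation to other work}
Besides \cite{ER}, solvability criteria in terms of the quiver were found in \cite{LR,RSS}; see \cite{LW} for recent work on blocks. For commutative complete intersections, which have finite complexity, solvability was conjectured by Halperin and proved in \cite{Per}. Our theorems do not imply that result, nor the exact count in \cite{ER}. Under (Fg), a tame self-injective algebra has complexity at most two \cite{BS,FW}, so it is covered by the results above.

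The use of Frobenius for large $p$ goes back to Deligne and Illusie \cite{DI} and, for noncommutative algebras, to Kaledin \cite{Kal}. Comparing the Hochschild homology of a bimodule with that of a tensor power is an idea of Lipshitz and Treumann \cite{LT}. We use it through a theorem of Lawson \cite{Law}, and Proposition~\ref{prop:nonzero} is a version with coefficients of an argument of Mathew \cite{Mat}. Auslander's algebra is used as a resolution of singularities in the spirit of \cite{KL}. What we add is the passage from these results on smooth algebras to Theorem~\ref{thm:weights}, and its consequences for $\HH^1$.

\subsection{Conventions}
The field $k$ is algebraically closed of characteristic zero, and $D=\Hom_k(-,k)$. Other base rings occur only in \S\ref{sec:weights} and in one example. The letter $A$ denotes a finite-dimensional $k$-algebra. Since our main statements are Morita invariant, we assume that $A$ is basic. We fix a complete set $e_1,\dots,e_s$ of primitive orthogonal idempotents and put $S=A/\rad A$, so that $b_n(A)=\dim\Tor^A_n(S,S)$. Tensor powers $M^{\otimes r}$ of a bimodule are taken over the algebra. For complexes of bimodules they are derived, and complexes are indexed homologically.

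\section{Derivations, gradings and syzygies}

Let $H$ be the identity component of the algebraic group of automorphisms of $A$ which fix every $e_i$. Its Lie algebra consists of the derivations which vanish on the $e_i$, and the map
\begin{equation}\label{eq:lie}
\Lie(H)\longrightarrow \HH^1(A)
\end{equation}
is surjective \cite[Lemma 2.2]{ER}. The kernel consists of the inner derivations given by elements of $\bigoplus_i e_iAe_i$, and is therefore solvable. Through the bar complexes, $H$ acts rationally on $\HH^n(A)$, $\HH_n(A)$ and $\Tor_n^A(S,S)$. The differential of the action on $\HH^n(A)$ is the Gerstenhaber bracket.

\begin{lem}\label{lem:integrate}
Let $\g$ be a semisimple Lie algebra with simply connected group $G$. Every embedding $\g\to\HH^1(A)$ is induced by a homomorphism $G\to H$. Conversely, if $\g$ is simple, then every non-trivial homomorphism $G\to H$ induces an embedding $\g\to \HH^1(A)$.
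\end{lem}
\begin{proof}
By Levi's theorem an embedding lifts along \eqref{eq:lie}. The resulting action of $\g$ on $A$ integrates to $G$. The multiplication and the $e_i$ are $\g$-invariant tensors, hence $G$-invariant. The converse holds because the kernel of \eqref{eq:lie} is solvable.
\end{proof}

A homomorphism from a torus $T$ to $H$ is the same as a grading of $A$ by the character lattice $L$ of $T$, with the $e_i$ in weight zero. The radical is then homogeneous. By a \emph{graded algebra} we mean the case $L=\ZZ$. For a finite-dimensional $\ZZ$-graded space $V$ we write $\mw(V)$ for its maximal weight, with $\mw(0)=-\infty$. We write $V\langle\mu\rangle$ for $V$ with all weights raised by $\mu$.

\begin{defn}
A \emph{graded $n$-th syzygy} of $A$, for $n\geq1$, is a bimodule $\Omega$ which fits into an exact sequence of finite-dimensional graded bimodules and weight-preserving maps
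\begin{equation}\label{eq:syz}
0\to\Omega\to P_{n-1}\to\dots\to P_0\to A\to 0
\end{equation}
with all $P_j$ projective.
\end{defn}

The next lemma holds over any field.

\begin{lem}\label{lem:splice}
Given \eqref{eq:syz}, there is a graded projective bimodule resolution of $A$ whose term in degree $qn+j$, for $0\leq j<n$, is $P_j\otimes_A\Omega^{\otimes q}$. Moreover $\Omega^{\otimes q}$ is a graded $qn$-th syzygy for $q\geq 1$.
\end{lem}
\begin{proof}
The sequence \eqref{eq:syz} splits as a sequence of left modules and as a sequence of right modules. So $\Omega$ is projective on each side, the sequence stays exact under $-\otimes_A\Omega^{\otimes q}$, and the bimodules $P_j\otimes_A\Omega^{\otimes q}$ are projective. Now splice these sequences for $q=0,1,2,\dots$
\end{proof}

For any grading by a lattice $L$, taking graded projective covers shows that the minimal projective bimodule resolution $P_\bullet$ of $A$ is graded. We denote its $n$-th syzygy by $\Omega^n$. The complex $S\otimes_AP_\bullet\otimes_AS$ has zero differential, so that
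\begin{equation}\label{eq:happel}
P_n\cong A\otimes_E\Tor^A_n(S,S)\otimes_EA,\qquad E=\textstyle\bigoplus_i ke_i,
\end{equation}
as graded bimodules (see \cite[\S1.5]{Hap}). Since $\Omega^n$ is a quotient of $P_n$, we obtain the following.

\begin{lem}\label{lem:tor}
Let $A$ be graded, with all weights in $[-a,a]$. Then every weight of $\Omega^n$ differs by at most $2a$ from a weight of $\Tor_n^A(S,S)$.\qed
\end{lem}

\subsection{Invertible bimodules}
For every graded algebra there is an isomorphism of graded spaces
\begin{equation}\label{eq:dual}
\HH_i(A,DA)\cong D\HH^i(A),
\end{equation}
and the bimodule $DA$ is invertible if $A$ is self-injective. We will need to know the weights in its tensor powers.

\begin{lem}\label{lem:drift}
Let $A$ be connected and graded by a lattice $L$, and let $X$ be an $L$-graded invertible bimodule. Then there are $m\geq 1$ and $\mu\in L$ such that $X^{\otimes qm}\cong A\langle q\mu\rangle$ as graded left modules, for all $q\geq 1$.
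\end{lem}
\begin{proof}
The equivalence $X\otimes_A-$ permutes the indecomposable projectives. Choose $m$ such that $Y=X^{\otimes m}$ fixes all of them up to isomorphism. Lifting the top of $Ye_i$ to a homogeneous element gives $Ye_i\cong Ae_i\langle\mu_i\rangle$ for some $\mu_i\in L$. Right multiplication is an isomorphism of graded spaces
\[
e_iAe_j\longrightarrow\Hom_A(Ye_i,Ye_j)\cong e_iAe_j\langle\mu_j-\mu_i\rangle .
\]
A non-empty finite subset of $L$ is not stable under a non-zero translation, so $\mu_i=\mu_j$ whenever $e_iAe_j\neq0$. As $A$ is connected, $Y\cong A\langle\mu\rangle$ as a graded left module, and the claim follows by induction on $q$.
\end{proof}

\begin{lem}\label{lem:form}
Let $A$ be self-injective, let $G\to H$ be a homomorphism from a connected semisimple group, and grade $A$ by a cocharacter of $G$. Then $(DA)^{\otimes r}\cong A$ as graded left modules, for all $r\geq 1$.
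\end{lem}
\begin{proof}
The lines $\soc(Ae_i)$ are pairwise non-isomorphic simple modules, so they are the only minimal left ideals of $A$. They are stable under $G$, which acts trivially on them because it has no non-trivial characters. Choose a $G$-stable complement to their sum, and a linear form $f$ which vanishes on this complement but on none of the lines. Then $f$ has weight zero and $\ker f$ contains no non-zero left ideal. Hence $x\mapsto xf$ is an isomorphism $A\to DA$ of graded left modules. The general case follows by induction on $r$.
\end{proof}

\section{Hochschild homology of graded algebras}\label{sec:weights}

This section is devoted to the following theorem, in which $A$ need not be self-injective.

\begin{thm}\label{thm:weights}
Let $A$ be a graded algebra and $M$ a graded invertible bimodule. Assume that $\HH_i(A,M)$ contains a non-zero element of weight $\lambda$. Then there is a constant $C>0$ such that
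\begin{equation}\label{eq:weights}
\lambda\ \leq\ \frac{\mw(M^{\otimes r})}{r}+C\cdot\frac{\max\{\mw(\Omega),0\}}{n}
\end{equation}
for all $n,r\geq 1$ and every graded $n$-th syzygy $\Omega$ of $A$.
\end{thm}

\subsection{Structure of the proof}
We proceed in four steps.
\begin{enumerate}
\item A Frobenius map, which is non-zero for smooth algebras: see \S\ref{sec:frob}.
\item Passage to an algebra of finite global dimension: see \S\ref{sec:aus}.
\item Reduction modulo $p$: see \S\ref{sec:red}.
\item Producing a class of weight $p\lambda$: see \S\ref{sec:class}.
\end{enumerate}
These are combined in \S\ref{sec:proof}. Topological Hochschild homology is used only in the first step.

For a prime $p$ we write $\FF=\overline{\FF}_p$, and $\OO$ for the strict henselisation of $\ZZ_{(p)}$. This is a henselian discrete valuation ring with $\OO/p\OO=\FF$, and it is a filtered colimit of \'etale $\ZZ$-algebras. If $\Lambda$ is a flat algebra over a commutative ring $B$ and $N$ is a complex of $B$-linear bimodules, then $\HH(\Lambda,N)$ denotes the Hochschild complex relative to $B$. A subscript indicates base change.

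\subsection{The Frobenius map}\label{sec:frob}
We first list the facts we use. The spectrum $\THH(\Lambda,N)$ is a module over the connective commutative ring spectrum $\THH(B)$, which has $\pi_0=B$. It is functorial in the pair $(\Lambda,N)$, and connective if $N$ is. Comparing cyclic bar constructions gives natural equivalences
\begin{equation}\label{eq:bc}
\begin{aligned}
\THH(\Lambda,N)\otimes_{\THH(B)}B&\simeq\HH(\Lambda,N),\\
\THH(\Lambda,N)\otimes_{\THH(B)}\THH(B')&\simeq\THH(\Lambda_{B'},N\otimes^L_BB')
\end{aligned}
\end{equation}
for a commutative $B$-algebra $B'$; compare \cite[\S2]{Mat} and \cite[\S1]{Law}. By a theorem of B\"okstedt (see \cite{LM}), $\pi_{2m-1}\THH(\ZZ)\cong\ZZ/m$ and $\pi_{2m}\THH(\ZZ)=0$ for $m\geq1$.

For a complex $X$ of $\FF$-vector spaces with an action of the cyclic group $C_p$, we write $X^{tC_p}$ for the Tate construction. Thus $\pi_iX^{tC_p}$ is the Tate hypercohomology $\widehat H^{-i}(C_p,X)$. An algebra over a field is \emph{smooth} if it is perfect as a bimodule.

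\begin{thm}[Lawson {\cite[\S1 and \S13]{Law}}]\label{thm:lawson}
Let $\Lambda$ be an $\FF$-algebra and $N$ a complex of bimodules. There is a natural action of $C_p$ on $\HH(\Lambda,N^{\otimes p})$, and a natural map of $\FF^{tC_p}$-modules
\[
\FF^{tC_p}\otimes_{\THH(\FF)}\THH(\Lambda,N)\longrightarrow\HH(\Lambda,N^{\otimes p})^{tC_p}.
\]
It is an equivalence if $\Lambda$ is smooth and $N$ has finite-dimensional total homology.
\end{thm}

The map is built from the Tate diagonal of \cite{NS}, and naturality refers to the pair $(\Lambda,N)$; see also \cite[\S6]{KMN}. The ring map $\THH(\FF)\to\FF^{tC_p}$ extends the Tate-valued Frobenius of $\FF$, so on $\pi_0$ it is $c\mapsto c^p$ \cite[\S IV.1]{NS}.

\begin{lem}\label{lem:range}
Let $\Lambda$ be a flat $\OO$-algebra and $N$ a complex of bimodules in non-negative degrees. Then the $\OO$-linear map $\pi_j\THH(\Lambda,N)\to\HH_j(\Lambda,N)$ is bijective for $j\leq 2p-2$.
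\end{lem}
\begin{proof}
Let $I$ be the fibre of $\THH(\ZZ)\to\ZZ$. After localising at $p$, it has no homotopy below degree $2p-1$. The Hochschild complex of $\OO$ relative to $\ZZ$ is $\OO$, as $\OO$ is a filtered colimit of \'etale algebras. By \eqref{eq:bc}, the fibre $J$ of $\THH(\OO)\to\OO$ is therefore $\THH(\OO)\otimes_{\THH(\ZZ)}I$. Since $\THH(\OO)$ is connective and $p$-local, $J$ has no homotopy below degree $2p-1$. The same then holds for $\THH(\Lambda,N)\otimes_{\THH(\OO)}J$, which is the fibre of $\THH(\Lambda,N)\to\HH(\Lambda,N)$.
\end{proof}

Assume in addition that the terms of $N$ are free over $\OO$. For $j\leq 2p-2$ we can now define
\[
\Phi:\ \HH_j(\Lambda,N)\cong\pi_j\THH(\Lambda,N)\longrightarrow\pi_j\THH(\Lambda_\FF,N_\FF)\longrightarrow\pi_j\HH(\Lambda_\FF,N_\FF^{\otimes p})^{tC_p}.
\]
This map is natural in $(\Lambda,N)$. If $\bar c\in\FF$ denotes the residue of $c\in\OO$, then
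\begin{equation}\label{eq:semilinear}
\Phi(cy)=\bar c^{\,p}\,\Phi(y).
\end{equation}

\begin{prop}\label{prop:nonzero}
In this situation, assume that $\Lambda_\FF$ is smooth, that $N$ has finite total rank over $\OO$, and that $\HH_*(\Lambda,N)$ is free of finite rank over $\OO$ and vanishes above degree $2p-2$. If $y\in\HH_j(\Lambda,N)$ is part of a basis, then $\Phi(y)\neq0$.
\end{prop}
\begin{proof}
Choose a basis $y=y_1,\dots,y_m$ of $\HH_*(\Lambda,N)$, with $y_l$ in degree $j_l$. By Lemma~\ref{lem:range} these classes lift, and the lifts define a map of $\THH(\OO)$-modules
\[
\textstyle\bigoplus_{l}\Sigma^{j_l}\THH(\OO)\longrightarrow\THH(\Lambda,N).
\]
Its cofibre $Z$ is connective, and $Z\otimes_{\THH(\OO)}\OO=0$ by \eqref{eq:bc}. This tensor product would preserve the lowest non-zero homotopy group of $Z$, so $Z=0$. By \eqref{eq:bc} again, $\THH(\Lambda_\FF,N_\FF)$ is free over $\THH(\FF)$ on the images of the $y_l$. Theorem~\ref{thm:lawson} now shows that the $\Phi(y_l)$ form a basis of a free module over the non-zero ring $\pi_*\FF^{tC_p}$.
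\end{proof}

\subsection{Passage to finite global dimension}\label{sec:aus}
From now on $A$, $M$, $i$ and $\lambda$ are as in Theorem~\ref{thm:weights}. Let $\ell$ be the Loewy length of $A$ and put
\[
\Gamma=\End_A\Big(\bigoplus_{j=1}^{\ell}A/\rad^jA\Big),
\]
using right modules. This algebra is graded. The projection $e$ onto the last summand has weight zero, and $e\Gamma e=A$. By a theorem of Auslander \cite{Aus}, the global dimension $g$ of $\Gamma$ is finite. So $\Gamma$ has a projective bimodule resolution of length $g$ \cite[\S1.5]{Hap}. We will prove \eqref{eq:weights} with
\[
C=i+g+1.
\]

Let $Q$ be the bar complex computing $\Gamma e\otimes^L_AM\otimes^L_Ae\Gamma$. Explicitly,
\[
Q_j=\bigoplus_{u+v=j}\Gamma e\otimes_k A^{\otimes_k u}\otimes_k M\otimes_k A^{\otimes_k v}\otimes_k e\Gamma .
\]
We have $e\Gamma\otimes^L_\Gamma\Gamma e=A$, and $M$ is projective on each side. Hence $Q^{\otimes m}\simeq\Gamma e\otimes_A^LM^{\otimes m}\otimes_A^Le\Gamma$. Moving the factor $\Gamma e$ cyclically to the other end gives an isomorphism of graded spaces
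\begin{equation}\label{eq:corner}
\HH_*(\Gamma,Q^{\otimes m})\cong\HH_*(A,M^{\otimes m})\qquad(m\geq1).
\end{equation}

In general $Q$ has unbounded homology, so Proposition~\ref{prop:nonzero} cannot be applied to it. We therefore consider the quotient complex
\[
F=\big(Q_i/dQ_{i+1}\to Q_{i-1}\to\dots\to Q_0\big).
\]
The kernel of $Q\to F$ has homology only in degrees greater than $i$, whence
\begin{equation}\label{eq:trunc}
\HH_i(\Gamma,Q)\xrightarrow{\ \sim\ }\HH_i(\Gamma,F).
\end{equation}
In particular, $\lambda$ is a weight of $\HH_i(\Gamma,F)$.

\subsection{Reduction modulo $p$}\label{sec:red}
Fix $n$, $r$ and a sequence \eqref{eq:syz}. Choose homogeneous bases of $M$, of $\Omega$, of the $P_j$, and of the four summands of $\Gamma$ cut out by $e$ and $1-e$. Let $R\subset k$ be a finitely generated subring containing all structure constants. We obtain graded $R$-forms $\Gamma_R$, $A_R=e\Gamma_Re$, $M_R$, $\Omega_R$ and $P_{j,R}$, and we define $Q_R$ and $F_R$ by the formulas above. After enlarging $R$ we may assume the following.
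\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} $M_R$ is projective as a left and as a right $A_R$-module.
\item\label{R2} The sequence \eqref{eq:syz} is defined and exact over $R$, and the $P_{j,R}$ are projective bimodules.
\item\label{R3} $\Gamma_R$ has a resolution of length $g$ by finitely generated projective bimodules.
\item\label{R4} All weight spaces of the terms of $F_R$ and of $\HH_*(\Gamma_R,F_R)$ are free over $R$.
\item\label{R5} $R$ is smooth over $\ZZ$.
\end{enumerate}
Indeed, over $k$ the first three properties are witnessed by finitely many linear maps, namely differentials, splittings of free covers and $k$-linear contracting homotopies, and we adjoin their matrix entries. Next we invert an element to make the weight spaces of $F_R$ free. By \ref{R3}, $\HH_j(\Gamma_R,F_R)=0$ for $j>i+g$, so \ref{R4} concerns finitely many finitely generated modules. Both \ref{R4} and \ref{R5} then hold after inverting one more element.

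The exact sequences in \ref{R2} and \ref{R3} split over $R$, so they survive any base change. The Hochschild complex of $(\Gamma_R,F_R)$ is a bounded below complex of free modules with free homology, so its homology commutes with base change as well. Finally, $M_R^{\otimes m}$ is projective over $R$ by \ref{R1}. Its base change to any field therefore has the same weights as $M^{\otimes m}$.

For all but finitely many primes $p$ there is a homomorphism $R\to\FF$. By \ref{R5} and Hensel's lemma it lifts to $R\to\OO$. We call such a prime \emph{good} if also $i+g\leq 2p-2$, and we fix a lift for each good prime. The proof of \eqref{eq:corner} works over $\FF$, and that of \eqref{eq:trunc} works over $\OO$.

\subsection{A class of weight $p\lambda$}\label{sec:class}

\begin{prop}\label{prop:class}
For every good prime $p$ there is a $j\leq p(i+g)$ such that $p\lambda$ is a weight of $\HH_j(A_\FF,M_\FF^{\otimes p})$.
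\end{prop}
\begin{proof}
The free $\OO$-module $\HH_i(\Gamma_\OO,F_\OO)$ has a basis element of weight $\lambda$. Let $y\in\HH_i(\Gamma_\OO,Q_\OO)$ be its preimage under \eqref{eq:trunc}. The map $Q\to F$ induces a $C_p$-equivariant map
\[
X=\HH(\Gamma_\FF,Q_\FF^{\otimes p})\longrightarrow Y=\HH(\Gamma_\FF,F_\FF^{\otimes p}).
\]
The pair $(\Gamma_\OO,F_\OO)$ satisfies the hypotheses of Proposition~\ref{prop:nonzero}. By naturality, $\Phi(y)\in\pi_iX^{tC_p}$ has non-zero image in $\pi_iY^{tC_p}$.

One can compute $Y$ by placing $p$ copies of $F_\FF$ around a circle and inserting the resolution from \ref{R3} in each of the $p$ gaps. So $Y$ has no homology above degree $p(i+g)$. The map $X\to Y$ therefore factors equivariantly through the truncation $X'=\tau_{\leq p(i+g)}X$. It follows that the image
\[
z\in\pi_i(X')^{tC_p}
\]
of $\Phi(y)$ is non-zero.

A unit $t\in\OO^\times$ defines an automorphism of the pair $(\Gamma_\OO,Q_\OO)$, acting by $t^w$ in weight $w$. This sends $y$ to $t^\lambda y$. By naturality and \eqref{eq:semilinear}, the induced $\FF$-linear automorphism of $\pi_i(X')^{tC_p}$ has $z$ as an eigenvector, with eigenvalue $\bar t^{\,p\lambda}$.

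The Postnikov filtration of $X'$ is finite and functorial. It induces a finite filtration of $\pi_i(X')^{tC_p}$ whose factors are subquotients of the groups $\widehat H^{j-i}(C_p,H_j(X))$ with $0\leq j\leq p(i+g)$. As $C_p$ is cyclic, such a group is naturally a subquotient of $H_j(X)$. Hence $\bar t^{\,p\lambda}$ is an eigenvalue of $t$ on the finite-dimensional space $\bigoplus_{j\leq p(i+g)}H_j(X)$. This means that $\bar t^{\,p\lambda}=\bar t^{\,w}$ for one of the finitely many weights $w$ of that space. Choose $t$ such that the order of $\bar t$ exceeds all the numbers $|w-p\lambda|$. Then $w=p\lambda$, and we conclude by \eqref{eq:corner}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weights}}\label{sec:proof}
Let $p$ be a good prime and take $j$ as in Proposition~\ref{prop:class}. Write $j=qn+u$ and $p=q'r+u'$ with $0\leq u<n$ and $0\leq u'<r$. We apply Lemma~\ref{lem:splice} to the reduction of \eqref{eq:syz}. It shows that $\HH_j(A_\FF,M_\FF^{\otimes p})$ is a graded subquotient of
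\[
P_{u,\FF}\otimes_\FF(\Omega_\FF)^{\otimes_\FF q}\otimes_\FF(M_\FF^{\otimes r})^{\otimes_\FF q'}\otimes_\FF M_\FF^{\otimes u'}.
\]
Each factor has the same weights as its counterpart over $k$. Thus
\[
p\lambda\ \leq\ c+q\cdot\max\{\mw(\Omega),0\}+q'\cdot\mw(M^{\otimes r}),
\]
where $c$ is the maximum of $\mw(P_u)+\mw(M^{\otimes u'})$ over $u<n$ and $u'<r$, and so is independent of $p$. We have $q\leq Cp/n$, and $q'/p$ tends to $1/r$ as $p$ grows. Dividing by $p$ and letting $p\to\infty$ through good primes gives \eqref{eq:weights}. Although $R$ depends on $n$ and $\Omega$, the constant $C=i+g+1$ does not. \qed

\section{Hochschild cohomology of algebras of finite complexity}

Let $\g$ be a simple Lie algebra with simply connected group $G$. Fix a maximal torus and positive roots, with fundamental weights $\omega_l$ and $\rho=\sum_l\omega_l$. We grade all $G$-modules by the cocharacter $\gamma$ which is the sum of the positive coroots. Then every non-trivial $G$-module has both positive and negative weights.

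\begin{lem}\label{lem:weyl}
There is a constant $\kappa>0$ such that $\dim V\geq\kappa\cdot\mw(V)^{d(\g)}$ for every non-zero finite-dimensional $G$-module $V$.
\end{lem}
\begin{proof}
We may assume that $V$ is irreducible, with highest weight $\eta=\sum_lm_l\omega_l$. Then $\mw(V)=\langle\eta,\gamma\rangle$, so $m_l\geq\mw(V)/\langle\rho,\gamma\rangle$ for some $l$. In Weyl's formula
\[
\dim V=\prod_{\alpha>0}\frac{\langle\eta+\rho,\alpha^\vee\rangle}{\langle\rho,\alpha^\vee\rangle}
\]
every factor is at least $1$. If $\langle\omega_l,\alpha^\vee\rangle>0$, then the factor is at least $m_l/h$, where $h=\max_\alpha\langle\rho,\alpha^\vee\rangle$. The number of such roots $\alpha$ is the dimension of $G/P$ for the maximal parabolic subgroup $P$ attached to $\omega_l$, and this is at least $d(\g)$.
\end{proof}

\begin{thm}\label{thm:main}
Let $A$ be self-injective or local, and let $\g\subset\HH^1(A)$ be a simple Lie subalgebra. Then there is an $\varepsilon>0$ such that $b_n(A)\geq\varepsilon n^{d(\g)}$ for all $n\geq1$.
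\end{thm}
\begin{proof}
Let $G$ act on $A$ as in Lemma~\ref{lem:integrate}, and grade $A$ by $\gamma$. We claim that there is a graded invertible bimodule $M$ such that $\mw(M^{\otimes r})=\mw(A)$ for all $r$, and such that $\HH_*(A,M)$ has a weight $\lambda>0$.

If $A$ is self-injective, take $M=DA$. The first condition holds by Lemma~\ref{lem:form}. The $G$-module $\HH^1(A)$ contains the adjoint representation, so it has a negative weight. By \eqref{eq:dual}, $\HH_1(A,DA)$ has a positive weight.

If $A$ is local, take $M=A$. The action of $G$ on $A$ is non-trivial and completely reducible. Hence so is the action on $\rad A/\rad^2A$, which generates the associated graded algebra. Since $A/\rad^2A$ is commutative, it is a quotient of $\HH_0(A)=A/[A,A]$. So $\HH_0(A)$ has a positive weight, and the claim is proved.

Now apply Theorem~\ref{thm:weights} to $\Omega^n$ and let $r\to\infty$. This gives $\mw(\Omega^n)\geq\lambda n/C$ for every $n\geq1$. By Lemma~\ref{lem:tor}, the $G$-module $\Tor^A_n(S,S)$ is non-zero and
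\[
\mw\big(\Tor^A_n(S,S)\big)\geq\lambda n/C-2a .
\]
Lemma~\ref{lem:weyl} yields the required bound for large $n$. As $b_n(A)\geq1$ for all $n$, we can shrink $\varepsilon$ to cover the remaining values.
\end{proof}

\begin{cor}\label{cor:small}
Let $A$ be self-injective or local.
\begin{enumerate}
\item Every simple subalgebra of $\HH^1(A)$ has rank less than $\cx(A)$.
\item If $\liminf b_n(A)/n=0$, then $\HH^1(A)$ is solvable.
\item If $\liminf b_n(A)/n^2=0$, then $\HH^1(A)\cong\mathfrak{sl}_2^{\oplus m}\ltimes\mathfrak r$ with $m\geq0$ and $\mathfrak r$ solvable.
\end{enumerate}
\end{cor}
\begin{proof}
The rank of $\g$ is at most $d(\g)$, and $d(\g)=1$ only for $\g=\mathfrak{sl}_2$. Now combine Theorem~\ref{thm:main} with the Levi decomposition.
\end{proof}

\section{Support varieties and periodic algebras}

We now apply Theorem~\ref{thm:weights} to gradings which need not come from a semisimple group.

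\begin{prop}\label{prop:bounded}
Let $A$ be a graded self-injective algebra. Assume that there is a finite set $W\subset\ZZ$ such that, for infinitely many $n$, some graded $n$-th syzygy of $A$ has all its weights in $W$. Then $\HH^*(A)$ is concentrated in weight zero.
\end{prop}
\begin{proof}
The hypothesis passes to the blocks of $A$, so we may assume that $A$ is connected. Let $m$ and $\mu$ be given by Lemma~\ref{lem:drift} for $X=DA$, and let $\lambda$ be a weight of $\HH_i(A,DA)$. In \eqref{eq:weights} take $M=DA$, let $r\to\infty$ through multiples of $m$, and let $n\to\infty$ through the given values. We find $\lambda\leq\mu/m$. The same argument for the opposite grading gives $\lambda\geq\mu/m$. By \eqref{eq:dual}, all of $\HH^*(A)$ lies in the single weight $-\mu/m$. This weight is zero, because it is the weight of $1\in\HH^0(A)$.
\end{proof}

\subsection{The action on the support variety}
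The algebra $A$ satisfies (Fg) if the commutative algebra $\HH^{\mathrm{ev}}(A)$ is finitely generated and $\Ext^*_A(S,S)$ is a finitely generated module over it. The \emph{support variety} $V_A$ is then the affine variety with coordinate ring $\HH^{\mathrm{ev}}(A)$ modulo its nilradical. For self-injective $A$ its dimension is $\cx(A)$ \cite[\S2]{EHSST}. The group $H$ acts on $V_A$. Differentiating, we obtain an action of $\HH^1(A)$ by vector fields, given by the Gerstenhaber bracket.

\begin{thm}\label{thm:fg}
Let $A$ be a self-injective algebra satisfying \textup{(Fg)}. A torus in $H$ which acts trivially on $V_A$ acts trivially on $\HH^*(A)$. The kernel of the action of $\HH^1(A)$ on $V_A$ is a nilpotent Lie algebra.
\end{thm}
\begin{proof}
Grade $A$ by a cocharacter of $H$ which acts trivially on $V_A$. Choose finitely many homogeneous generators of $\HH^{\mathrm{ev}}(A)$. Those of non-zero weight vanish on $V_A$, so they are nilpotent. Hence $\HH^{\mathrm{ev}}(A)$ has only finitely many weights. The same is then true of the finitely generated graded module $\Ext^*_A(S,S)$, and of its degreewise dual $\Tor_*^A(S,S)$. By Lemma~\ref{lem:tor} and Proposition~\ref{prop:bounded}, the cocharacter acts trivially on $\HH^*(A)$. This proves the first statement, since a torus is generated by the images of its cocharacters.

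Let $K$ be the identity component of the kernel of the action of $H$ on $V_A$. As $k$ has characteristic zero, $\Lie(K)$ is the kernel of the action of $\Lie(H)$. So its image $\mathfrak n$ in $\HH^1(A)$ is the kernel we are interested in. By the first statement, the image of $K$ in $\GL(\HH^1(A))$ is a connected group with trivial maximal torus. It is therefore unipotent. Hence $\ad x$ is nilpotent for every $x\in\mathfrak n$, and $\mathfrak n$ is nilpotent by Engel's theorem.
\end{proof}

In complexity two this also bounds the number of simple factors. We use the varieties $V(N)\subset V_A$ of modules from \cite{SS,EHSST}. For self-injective $A$ with (Fg), $V_A$ is the union of the varieties of the simple modules, and $V(N)$ is trivial only for projective $N$. In a short exact sequence, the variety of each term lies in the union of the other two. The projectivised variety of an indecomposable non-projective module is connected \cite[\S7]{EHSST}.

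\begin{cor}\label{cor:two}
Let $A$ be a connected self-injective algebra of complexity two satisfying \textup{(Fg)}. If $\HH^1(A)$ is not solvable, then its Levi factor is $\mathfrak{sl}_2$, and the projectivisation $X$ of $V_A$ is an irreducible rational curve.
\end{cor}
\begin{proof}
We first check that $X$ is connected. If not, then because $A$ is connected there is a non-split extension $N$ of two simple modules whose projectivised varieties lie in different connected components of $X$. The projectivised variety of $N$ is then the disjoint union of these two non-empty sets, which is impossible. So $X$ is a connected curve.

Let $G$ be the simply connected group of a Levi factor, acting as in Lemma~\ref{lem:integrate}, and let $G_1$ be a simple factor of $G$. If $G_1$ acted trivially on $X$, then it would act trivially on the cone $V_A$, since it has no non-trivial characters. This contradicts Theorem~\ref{thm:fg}. So $G_1$ acts non-trivially on some irreducible component $X_1$. The normalisation of $X_1$ must then be $\mathbb P^1$, and $G_1$ surjects onto $\mathrm{PGL}_2$. In particular $G_1$ is transitive on $X_1$. The points where $X_1$ meets other components form a finite invariant set, which must be empty. Hence $X=X_1$. No simple factor lies in the kernel of $G\to\mathrm{PGL}_2$, so $\Lie(G)\cong\mathfrak{sl}_2$.
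\end{proof}

\subsection{Periodic algebras}
Suppose that $A$ is connected and that every simple module is periodic. By \cite[Theorem 1.4 and Lemma 1.5]{GSS}, $A$ is then self-injective, and for some $n\geq 1$ the bimodule $\Omega^n$ is a twist of $A$ by an automorphism. We do not assume that this automorphism has finite order, so (Fg) is not available.

\begin{thm}\label{thm:periodic}
Let $A$ be a connected algebra all of whose simple modules are periodic. Then $\HH^1(A)$ has a nilpotent ideal of codimension at most one.
\end{thm}
\begin{proof}
The numbers $b_j(A)$ are bounded, so $\HH^1(A)$ is solvable by Corollary~\ref{cor:small}. The image $\overline H$ of $H$ in $\GL(\HH^1(A))$ has Lie algebra $\ad\HH^1(A)$. It is therefore a connected solvable group.

Grade $A$ by the character lattice of a maximal torus $T$ of $H$, and choose $n$ such that $\Omega^n$ is invertible. Let $m$ and $\mu$ be given by Lemma~\ref{lem:drift} for $X=\Omega^n$, and let $T_0\subset T$ be the identity component of the kernel of the character $\mu$. For the grading by any cocharacter of $T_0$, the bimodules $(\Omega^n)^{\otimes qm}$ have the same weights as $A$. They are graded $qmn$-th syzygies by Lemma~\ref{lem:splice}. So $T_0$ acts trivially on $\HH^1(A)$, by Proposition~\ref{prop:bounded}.

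It follows that a maximal torus of $\overline H$ has dimension at most one. The unipotent radical $U$ of $\overline H$ thus has codimension at most one. The ideal $\{x\in\HH^1(A)\mid\ad x\in\Lie(U)\}$ has the same codimension, and it is nilpotent by Engel's theorem.
\end{proof}

\begin{rem}
By a result of Dugas \cite[\S3]{Dug}, the hypothesis holds for every connected self-injective algebra of complexity one. Examples are the deformed preprojective algebras of generalised Dynkin type \cite{ES} and the non-simple blocks of endomorphism algebras of $d\ZZ$-cluster tilting objects \cite{JM}. The latter include the contraction algebras of flops of smooth threefolds. The codimension need not be zero, since $\HH^1(k[x]/(x^n))$ is not nilpotent for $n>2$ \cite[Example 4.8]{ER}.
\end{rem}

\section{Trivial extensions}

For an arbitrary basic algebra $B$, the trivial extension $T(B)=B\ltimes DB$ is symmetric, and every automorphism of $B$ extends to it. By Lemma~\ref{lem:integrate}, a simple subalgebra of $\HH^1(B)$ also embeds in $\HH^1(T(B))$. So Theorem~\ref{thm:main} says something about every algebra. With $S=B/\rad B$ one has the standard formula
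\begin{equation}\label{eq:triv}
\Tor^{T(B)}_n(S,S)\cong\bigoplus_{m=0}^nH_{n-m}\big(S\otimes^L_B(DB)^{\otimes^L_Bm}\otimes^L_BS\big).
\end{equation}
To see it, replace $DB$ by a projective bimodule resolution $N$, and $S$ by projective resolutions over $B$. Then use the normalised bar construction of $B\ltimes N$ relative to $B$. Its bar differentials vanish, because $N$ has square zero and acts as zero on the resolutions of $S$.

\subsection{Algebras of finite global dimension}
If $B$ has finite global dimension, then $-\otimes^L_BDB$ is the Serre functor of its bounded derived category. Let $s_m(B)$ be the total dimension of the homology of $(DB)^{\otimes^L_Bm}$.

\begin{cor}\label{cor:serre}
Let $B$ have finite global dimension, and assume that $s_m(B)=O(m^c)$ for a real number $c\geq0$. Then $d(\g)\leq c$ for every simple subalgebra $\g$ of $\HH^1(B)$.
\end{cor}
\begin{proof}
The module $S$ is perfect on both sides. So the total homology of the $m$-th complex in \eqref{eq:triv} has dimension $O(s_m(B))$, and $\sum_{n\leq N}b_n(T(B))=O(N^{c+1})$. By Theorem~\ref{thm:main}, this sum is at least a positive multiple of $N^{d(\g)+1}$.
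\end{proof}

\subsection{Assorted examples}\label{sec:examples}
We finish by showing to what extent the bound is sharp and the hypotheses are needed.
\begin{enumerate}
\item The exterior algebra of $k^m$ is local and self-injective, with $b_n=\binom{n+m-1}{m-1}$. It carries an action of $\mathrm{SL}_m$, and of $\mathrm{Sp}_m$ for even $m$. So the bound $\cx(A)\geq d(\g)+1$ is attained in types $A$ and $C$.

\item Let $X$ be a smooth quadric of dimension $d\geq3$, let $\mathcal T$ be Kapranov's tilting bundle \cite{Kap}, and put $B=\End(\mathcal T)$. The summands of $\mathcal T$ are homogeneous, so $\mathrm{Spin}_{d+2}$ acts non-trivially on $B$, fixing the idempotents. We have
\[
(DB)^{\otimes^L_Bm}\simeq\RHom(\mathcal T,\mathcal T\otimes\omega_X^{m})[md].
\]
For large $m$ this has homology only in degree $(m-1)d$, of dimension $O(m^d)$. By \eqref{eq:triv}, $b_n(T(B))=O(n^d)$. So the bound is attained in types $B$ and $D$, and also for $G_2\subset\mathrm{Spin}_7$. We make no claim of sharpness in types $E$ and $F$.

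\item Let $B$ be the tensor product of the Kronecker algebra and the path algebra of type $A_2$. The Kronecker algebra is derived equivalent to $\mathbb P^1$, and in type $A_2$ the cube of the Serre functor is the shift. So the homology of $(DB)^{\otimes^L_Bm}$ has dimension $O(m)$ and lies in degrees $4m/3+O(1)$. Hence $T(B)$ has complexity two, and $\mathfrak{sl}_2\subset\HH^1(T(B))$. This algebra is wild, because $B$ has the path algebra of $\bullet\rightrightarrows\bullet\to\bullet$ as an idempotent subalgebra. Thus $\mathfrak{sl}_2$ occurs in complexity two for symmetric algebras other than the single tame one found in \cite[Theorem 1.3]{ER}.

\item The path algebra of the quiver with two vertices and $m\geq 2$ parallel arrows has complexity zero and $\HH^1\cong\mathfrak{sl}_m$. So Theorem~\ref{thm:main} fails for general algebras.

\item In characteristic $p>2$, the algebra $k[x]/(x^p)$ is periodic and its first Hochschild cohomology is the Witt algebra, which is not solvable \cite[Example 2.6]{ER}. Its reduced automorphism group is solvable, however. Our proof needs infinitely many primes, and it leaves open whether Theorem~\ref{thm:main} holds in positive characteristic for simple algebraic subgroups of the outer automorphism group.
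\end{enumerate}

\end{document}
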